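\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{\mathbf i}
\newcommand{\CC}{\mathcal C}
\newcommand{\Cc}{\mathfrak C}
\newcommand{\Sm}{\mathcal S}
\newcommand{\NN}{\mathcal N}
\newcommand{\MM}{\mathcal M}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}

\begin{document}

\title{Symmetries of smooth Lagrangian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct $C^\infty$ Lagrangian torus fibrations on Calabi--Yau hypersurfaces of every dimension, including the quintic threefold and its mirror. Every Lagrangian section of these fibrations is fixed by a unique fiber-preserving anti-symplectic involution. We obtain the same conclusion over simple affine three-manifolds. The corresponding theorem of Casta\~no-Bernard, Matessi and Solomon concerns piecewise smooth fibrations of six-manifolds and a restricted class of sections. Our main step smooths a conical fibration along a Liouville skeleton. In dimension six it gives a smooth model of the negative vertex.
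\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of result}
Let $(X,\omega)$ be a symplectic manifold of dimension $2n$. As in \cite{CMS}, a continuous map $f:X\to B$ to an $n$-manifold is a \emph{Lagrangian fibration} when every fiber is a smooth Lagrangian submanifold away from a closed nowhere dense subset. Casta\~no-Bernard and Matessi \cite{CBM} built a class $\CC$ of such fibrations over simple integral affine three-manifolds with singularities. The main theorem of \cite{CMS} says that for $f\in\CC$, and for a Lagrangian section $\sigma$ in a certain class $\Cc$, exactly one anti-symplectic involution $\phi$ of $X$ satisfies
\begin{equation}\label{eq:inv}
f\circ\phi=f,\qquad \phi\circ\sigma=\sigma .
\end{equation}
Near a negative vertex these fibrations are only piecewise smooth, and a section of class $\Cc$ has to agree there with one prescribed section. For arbitrary sections the statement is false (Remark~\ref{rem:C}). To treat all sections one therefore needs better fibrations.

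We say that $f$ is of \emph{class $\Sm$} if it is a proper surjective $C^\infty$ map, the functions pulled back from $B$ Poisson commute, and in every fiber the regular points of $f$ form a connected dense subset. Such a map is a Lagrangian fibration whose regular fibers are tori. Its sections are always taken to be smooth.

Let $V$ be a smooth projective toric variety with $-K_V$ nef, and let $\Pi$ be the polytope of $-K_V$. We call $V$ \emph{unimodular} if some height function on the lattice points of $\partial\Pi$ induces a triangulation of each facet by unimodular simplices. Projective spaces are unimodular.

\begin{thm}\label{tm:hyp}
Let $V$ be unimodular of complex dimension $n+1\ge3$. Let $X\subset V$ be a smooth anticanonical hypersurface, with any K\"ahler form whose class is the restriction of a K\"ahler class of $V$. There is a fibration $f:X\to S^n$ of class $\Sm$ with the following properties.
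\begin{itemize}
\item[(i)] It has a Lagrangian section.
\item[(ii)] For \emph{every} Lagrangian section $\sigma$ there is a unique anti-symplectic involution satisfying \eqref{eq:inv}.
\item[(iii)] The critical locus is a finite union of symplectic submanifolds of codimension four, and $df$ has rank at most $n-2$ along it.
\end{itemize}
\end{thm}

By (iii) and the Sard--Federer theorem \cite[3.4.3]{Fed}, the discriminant has Hausdorff codimension at least two. The next theorem covers all the affine three-manifolds used to define $\CC$.

\begin{thm}\label{tm:aff}
Let $(B,\Delta,\mathscr A)$ be a compact simple integral affine three-manifold with singularities whose negative vertices are straight. One can bend the legs of $\Delta$ within their invariant planes, in arbitrarily small neighborhoods of the negative vertices, so that the following holds. The Lagrangian torus bundle over $B\setminus\Delta$ has a compactification $f:X\to B$ of class $\Sm$ with discriminant $\Delta$, and the zero section extends to it. For every Lagrangian section $\sigma$ of $f$ there is a unique anti-symplectic involution satisfying \eqref{eq:inv}.
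\end{thm}

\begin{thm}\label{tm:tw}
Let $f$ be as in Theorem~\ref{tm:hyp} or~\ref{tm:aff}, and let $\sigma_0,\sigma_1$ be any two Lagrangian sections. Exactly one fiber-preserving symplectomorphism and exactly one fiber-preserving anti-symplectomorphism carry $\sigma_0$ to $\sigma_1$. The latter is an involution.
\end{thm}

We do not claim that these fibrations are special Lagrangian for a Ricci-flat metric. Nor do we prove that the manifold of Theorem~\ref{tm:aff} is symplectomorphic to the one built in \cite{CBM} over the same base.

\subsection{Smoothness and mirror symmetry}
In \cite{CMS} the involution is proposed as the mirror of the duality functor, and the symplectomorphism of Theorem~\ref{tm:tw} as the mirror of tensoring with a line bundle. Any Lagrangian section should be allowed to play the role of the structure sheaf, so one wants both symmetries for all sections. Solomon \cite{So} uses such involutions to prove unobstructedness of smooth fibers. He also obtains individual invariant tori by parallel transport in degenerations.

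Gross \cite{Gr1} studied Lagrangian fibrations of Calabi--Yau manifolds under the assumption that they are $C^\infty$, and showed that translations then extend over the singular fibers. The difficulty is to produce such fibrations. Topological fibrations were constructed in \cite{Gr2}, and announced in all dimensions in \cite{RZ}. Ruan \cite{Ru1,Ru2} constructed piecewise smooth Lagrangian fibrations of hypersurface threefolds with a graph as discriminant. He leaves open how smooth they can be made \cite[\S2]{Ru1}. Fern\'andez de Bobadilla and Pe\l ka \cite{FP} construct fibrations by Lagrangian tori for general maximal degenerations.

The work closest to ours is that of Evans and Mauri \cite{EM}. They obtain a continuous fibration on the negative vertex by extending a fibration of its contact boundary along the Liouville flow, with the skeleton as central fiber. We borrow this idea. They do not consider smoothness across the strata. We also recall an announcement by Mak, Matessi, Ruddat and Zharkov of Lagrangian fibrations on Calabi--Yau hypersurfaces with skeleta as singular fibers, of which we have not seen a written account. To our knowledge, no $C^\infty$ Lagrangian fibration with a section was known on the quintic, or even on the negative vertex.

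\subsection{Idea of proof}
For a fibration of class $\Sm$, one involution gives all the others (Section~\ref{sec:sym}). So we look for a smooth fibration preserved by complex conjugation. We first cut off the small monomials in the equation of $X$, in the spirit of \cite{Mi,Ab}. The hypersurface then becomes locally a product of a cotangent bundle of a torus with a version of
\[
x_0\cdots x_k=1+z_1+\dots+z_l .
\]
We fiber these models by induction. The smaller models give a fibration outside a compact set, and the Liouville flow extends it up to the skeleton.

Two new steps make the result smooth. We arrange that the skeleton is the closure of a single stable manifold $T^k\times\R^l$. We then change the fibers near this manifold by an explicit generating function. The new map is a submersion along $T^k\times\R^l$, and its last $l$ components vanish to infinite order on the rest of the skeleton.

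\section{Lagrangian fibrations}

Following \cite[\S2]{Ru1}, we take a section as the base. This fixes the smooth structure of the base and makes it easy to compare fibrations on overlaps.

\begin{defi}
Let $\iota$ be an anti-symplectic involution of $X$ and let $L$ be a component of its fixed locus. A \emph{real fibration} is a map $f:X\to L$ of class $\Sm$ with $f|_L=\mathrm{id}$ and $f\circ\iota=f$.
\end{defi}

The Poisson commutativity in the definition of $\Sm$ says exactly that $\ker df$ is coisotropic at each point.

\begin{rem}\label{rem:C}
Let $f\in\CC$ have a negative vertex, and let $b$ be the center of its amoeba. Near $f^{-1}(b)$, one component of $f$ generates a circle action. The reduced space at level zero is an open subset of $(\C^*)^2\subset\C^2$ with its standard torus fibration, and the fixed points map to the line $v_1+v_2+1=0$ \cite[\S3.4]{CMS}.

An involution as in \eqref{eq:inv} descends to a homeomorphism of this reduced space. It preserves the line and is anti-symplectic off it, so it inverts the torus action. On the torus over $b$ it is therefore $q\mapsto 2s-q$, where $s$ is the position of $\sigma(b)$. The line meets this torus in two points $\pm q_0$, which forces $4s=0$. A small circle-invariant Hamiltonian perturbation of $\sigma$ destroys this equality. So some Lagrangian sections of $f$ admit no involution.
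\end{rem}

\section{Local existence}\label{sec:local}

\subsection{The models}
Throughout, $I$ and $J$ are nonempty subsets of two fixed finite sets, and $N$ is any sufficiently large number. On $\C^I\times T^*T^J$ we use coordinates $x_i=\sqrt{2r_i}\,e^{\ii\theta_i}$ and $(p_j,q_j)$. Put
\[
\lambda=\sum r_i\,d\theta_i+\sum p_j\,dq_j,\qquad
E=\sum r_i\partial_{r_i}+\sum p_j\partial_{p_j},
\]
and $\iota(x,p,q)=(\bar x,p,-q)$. The symplectic form is $d\lambda$, and $\{p_j,q_j\}=1$.

For a complex function $W$ put $D(W)=\{\operatorname{Re}W,\operatorname{Im}W\}$. This is a quadratic form in $dW$, and we also apply $D$ to complex covectors. At a zero of $W$ we have $D(uW)=|u|^2D(W)$. If $D(W)>0$ along $\{W=0\}$, then this set is a symplectic submanifold.

Fix a smooth nondecreasing function $\beta$ that vanishes exactly on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. Fix a function $\eta$, smooth on $(0,\infty)$, with $\eta(r)\le\sqrt r$ and equality near $0$, with $\eta'>0$ on $(0,2)$, and with $\eta=1$ on $[2,\infty)$. Let $a(s)=e^s\beta(s+N)$, and define $p_*=p_*(p)$ by $\sum_j a(p_j-p_*)=1$. Then $\max p\le p_*\le\max p+\log|J|$. Put
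\begin{gather*}
a_j=a(p_j-p_*),\qquad a_j'=a'(p_j-p_*),\qquad P=\sum_j a_je^{\ii q_j},\\
\hat x_i=\eta(r_i/N^2)e^{\ii\theta_i},\qquad
\chi=1-\sum_i\prod_{i'\ne i}\beta(r_{i'}-r_i-1).
\end{gather*}
Thus $|P|\le1$ and $0\le\chi\le1$. We have $\chi=1$ when the two smallest $r_i$ differ by at most $1$. We have $\chi=0$ when they differ by at least $2$, or when $|I|=1$. The local model is
\[
X_{I,J}=\Big\{\prod_{i}\hat x_i=\tfrac12\chi P\Big\}.
\]

\begin{lem}\label{lem:P}
Let $a_{j_0}$ be the largest $a_j$, and let $\mathcal E=\sum_j a_j'|e^{\ii q_j}-e^{\ii q_{j_0}}|^2$. There are constants $c,C>0$, independent of $N$, such that
\[
D(P)\ge c\,\mathcal E\ge c(1-|P|)^2,\qquad |EP|\le C,\qquad \big|E|P|\big|\le CN\,D(P),
\]
the last wherever $P\neq0$.
\end{lem}
\begin{proof}
We have $a_j\le a_j'\le Ce^{p_j-p_*}$, so $A'=\sum a_j'$ lies between $1$ and a constant. Since $\partial p_*/\partial p_j=a_j'/A'$,
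\[
D(P)=\sum_{j,j'}a_j\frac{\partial a_{j'}}{\partial p_j}\cos(q_j-q_{j'})
=\frac1{A'}\sum_{j,j'}a_ja_j'a_{j'}'\big(1-\cos(q_j-q_{j'})\big).
\]
The terms with $j=j_0$ give $D(P)\ge c\,\mathcal E$. By convexity $|P-e^{\ii q_{j_0}}|^2\le\mathcal E$, so $\mathcal E\ge(1-|P|)^2$.

Next, $Ea_j=a_j'(p_j-\sum a_{j'}'p_{j'}/A')$. The exponential bound on $a_j'$ gives $|EP|\le C$. Also $|Ea_j|\le Na_j'$, because $a_j'\ne0$ only if $p_*-N<p_j\le p_*$. Write $P=|P|e^{\ii\vartheta}$. As $\sum Ea_j=0$,
\[
E|P|=-\tfrac12\sum_j(Ea_j)\,|e^{\ii q_j}-e^{\ii\vartheta}|^2 .
\]
Since $|e^{\ii\vartheta}-e^{\ii q_{j_0}}|\le2|P-e^{\ii q_{j_0}}|$, this is bounded in absolute value by $CN\mathcal E$.
\end{proof}

\begin{lem}\label{lem:symp}
Let $0<\epsilon\le\frac12$ and $\chi_s=(1-s)\chi+s$ with $0\le s\le1$. Then $W=\prod\hat x_i-\epsilon\chi_sP$ satisfies $D(W)>0$ along its zero set.
\end{lem}
\begin{proof}
The function $\chi_s$ Poisson commutes with $\prod\hat x_i$ and with $P$. Hence
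\[
D(W)=\sum_iD(\hat x_i)\prod_{i'\ne i}|\hat x_{i'}|^2+\epsilon^2\chi_s^2D(P).
\]
All terms are nonnegative, and $D(\hat x_i)>0$ when $|\hat x_i|<1$. At a zero of $W$ we have $\prod|\hat x_i|\le\frac12$, so the sum over $i$ is positive unless two of the $x_i$ vanish. In that case $\chi_s=1$ and $P=0$, and the last term is positive.
\end{proof}

From now on constants may depend on $N$ unless we say otherwise. Let $Z$ be the Liouville field of $\lambda|_{X_{I,J}}$, that is, the symplectic projection of $E$. Take $W$ to be the equation of $X_{I,J}$. On $X_{I,J}$ we have $\min r_i<2N^2$. There $W$ and $D(W)$ depend only on the angles, on $\min(r_i,2N^2+2)$ and on $\max(p_j-p_*,-N)$. By compactness $D(W)$ is bounded below. Since $EW$ and the angular derivatives of $W$ are bounded,
\begin{equation}\label{eq:euler}
Zr_i=r_i+O(1),\qquad Zp_j=p_j+O(1).
\end{equation}

The functions $\mu_i=r_i+\sum_jp_j$ generate an action of $T^I$ on $X_{I,J}$, and $Z\mu_i=\mu_i$. The model is also invariant under $\iota$, and under the \emph{translations} that add one constant to all the $p_j$. The action of $T^I$ is free exactly off
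\[
\Sigma=\{\text{at least two of the }x_i\text{ vanish}\}\subset X_{I,J}.
\]
Label one element of $I$ by $0$. Let $T\subset T^I$ be the subtorus generated by $t=(r_i-r_0)_{i\ne0}$.

Let $L_{I,J}\subset X_{I,J}$ be the set where all $x_i\ge0$ and $q=0$. It is open and closed in the fixed locus of $\iota$. Along it the orbits of $T$ are free and tangent to the $(-1)$-eigenspace of $\iota$, so $t$ restricts to a submersion. For each $t$ the equation $\prod\eta(r_i/N^2)=\chi/2$ has one solution $r$. Hence $(t,p)$ are global coordinates on $L_{I,J}$. We regard $L_{I,J}$ as a hypersurface in $(r,p)$-space.

\subsection{Product regions}
For nonempty $I'\subset I$ and $J'\subset J$ put
\[
U_{I',J'}(C)=\{r_i>C\text{ for }i\notin I',\quad p_j<\max p-C\text{ for }j\notin J'\}\subset X_{I,J}.
\]
When $C>2N^2+2$, there is a map
\[
\pi:U_{I',J'}(C)\to X_{I',J'},\qquad
\pi(x,p,q)=\Big(x_{I'},\ p_{J'},\ q_{J'}-\sum_{i\notin I'}\theta_i\Big).
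\]
Complete $\pi$ by the conjugate pairs $(r_i+\sum_{J'}p_j,\theta_i)$ for $i\notin I'$ and $(p_j,q_j)$ for $j\notin J'$. This embeds $U_{I',J'}(C)$ as an open subset of the product of $X_{I',J'}$ with the cotangent bundle of a torus. The embedding respects $\lambda$ and $\iota$, and the maps $\pi$ are compatible with composition.

\begin{thm}\label{thm:local}
There are real fibrations $F_{I,J}:X_{I,J}\to L_{I,J}$ with critical locus $\Sigma$, and a constant $C_0$, such that:
\begin{itemize}
\item[(a)] $F_{I,J}=\big(r_i-\sum_j\delta_j,\ p_j+\delta_j\big)$, where the functions $\delta_j=\delta_j^{I,J}$ are bounded and invariant under $T^I$ and the translations;
\item[(b)] on $U_{I',J'}(C_0)$ we have $\delta_j^{I,J}=\delta_j^{I',J'}\circ\pi$ for $j\in J'$, and $\delta_j^{I,J}=0$ for $j\notin J'$.
\end{itemize}
\end{thm}

Condition (b) says that $F_{I,J}$ is there the product of $F_{I',J'}$ with the standard torus fibration. We prove the theorem by induction on $|I|+|J|$ in Sections~\ref{ss:base}--\ref{ss:smooth}.

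\subsection{Toric and focus-focus fibrations}\label{ss:base}
If $|I|=1$ or $|J|=1$, take $\delta=0$. The fibers are the orbits of a free Hamiltonian torus action.

If $I=J=\{0,1\}$, then $\mu_0,\mu_1,p_0-p_1$ Poisson commute and are coordinates on $L_{I,J}$. Let $F_{I,J}$ be the retraction that preserves them. Off $\Sigma$ the map $(t,p,q)$ is a submersion, hence so is $F_{I,J}$. Modulo $T^I$, each fiber is a circle with coordinate $q_0-q_1$, and it meets $\Sigma$ in at most one point. Condition (a) holds because $t$ is preserved and $\min r_i$ is bounded. Condition (b) holds because $\delta=0$ wherever $|P|=1$ or $\chi=0$. Near $\Sigma$,
\[
t=\tfrac12(|x_1|^2-|x_0|^2),\qquad p_0-p_1=c\operatorname{Re}(x_0x_1e^{-\ii q_0})+O(|x|^4)
\]
with $c>0$. So the singularity is nondegenerate of focus-focus type.

In the remaining cases write $|I|=k+1$ and $|J|=l+1$, with $k,l\ge1$. The circle generated by $\mu_0$ acts freely, and the translations identify its reduced spaces. Let $\bar X=\{\mu_0=0\}/S^1$, and let $\bar L\cong\R^{k+l}$ be the image of $L_{I,J}\cap\{\mu_0=0\}$. The objects $\lambda,Z,\iota,T,t,\Sigma$ descend to $\bar X$. A real fibration $\bar X\to\bar L$ preserving $t$ lifts uniquely to a real fibration of $X_{I,J}$ that preserves $\mu$ and commutes with translations. So we work on $\bar X$.

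\subsection{The skeleton}
Let $\varphi^s$ be the Liouville flow on $\bar X$. Let $K$ be the skeleton, that is, the set of points with bounded forward orbit. By \eqref{eq:euler} the flow is complete, $K$ is compact, and the backward orbit of a compact set is relatively compact. An \emph{admissible change} replaces $\lambda$ by $\lambda+dh$, where $h$ is compactly supported, $T$-invariant and odd under $\iota$. It preserves these facts and the identity $Zt=t$.

\begin{prop}\label{pr:skel}
After an admissible change the following hold.
\begin{itemize}
\item[(i)] $K\cap\bar L$ is a single point $o$. Near $T\cdot o$ there are coordinates $(\theta,t,\xi,\zeta)\in T\times\R^k\times\R^l\times\R^l$, centered at $o$, in which $\omega=dt\wedge d\theta+d\zeta\wedge d\xi$, $\iota=(-\theta,t,-\xi,\zeta)$, and
\begin{equation}\label{eq:lin}
Z=t\partial_t-\alpha\,\xi\partial_\xi+(1+\alpha)\,\zeta\partial_\zeta,\qquad\alpha>0 .
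\end{equation}
\item[(ii)] $K$ is the disjoint union of $\Theta=K\cap\Sigma$ and the stable manifold $K^\circ$ of $T\cdot o$.
\item[(iii)] $K^\circ$ is dense in $K$.
\end{itemize}
\end{prop}

\begin{proof}
Since $Zt=t$, the skeleton lies in $\{t=0\}$. This set meets $\Sigma$ in $\Sigma_0=\{x=0,\ P=0\}$. Put $M=(\{t=0\}\setminus\Sigma_0)/T$.

\emph{Step 1: a Lyapunov function.} On $\{t=0\}$ all $r_i$ equal the increasing function $r=r(|P|)$ defined by $\eta(r/N^2)^{k+1}=|P|/2$. Since $k\ge1$, we have $r\ge N^2|P|/2$. Before reduction by $\mu_0$, the reduced Liouville form is $\lambda_0=\sum p_jdq_j+r\,d\vartheta$, where $\vartheta=\arg P$. Evaluate the identity $d\lambda_0(Z,\cdot)=\lambda_0$ on the vector field $\{|P|,\cdot\}$, and use $\{|P|,\vartheta\}=D(P)/|P|$. By Lemma~\ref{lem:P}, for large $N$,
\begin{equation}\label{eq:lyap}
\Big(1+\frac{r'D(P)}{|P|}\Big)Z|P|=E|P|+\frac{rD(P)}{|P|}\ge\frac{rD(P)}{2|P|}.
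\end{equation}
So $Z|P|>0$ where $0<|P|<1$. For $|P|\le\frac12$ the quantity $r'D(P)/|P|$ is bounded below, and therefore
\begin{equation}\label{eq:rep}
Zr\ge cr\qquad\text{on }\{t=0,\ |P|\le\tfrac12\}.
\end{equation}

Where $|P|=1$ we have $d|P|=0$ and $d\vartheta=\sum a_jdq_j$, so $Z=\sum(p_j+ra_j)\partial_{p_j}$. The differences $a_j-a_{j'}$ and $p_j-p_{j'}$ never have opposite signs. Hence $\Psi=\sum(p_j-p_{j'})^2$ satisfies $Z\Psi\ge2\Psi$ there. The only point of $M$ with $|P|=1$ and $\Psi=0$ is the image of the point $o\in\bar L$ where $t=0$ and all $p_j$ are equal.

The limit set of a bounded forward orbit in $M$ is compact and invariant, and it lies in $\{|P|=1\}$. So it is this point. This proves (ii), and $K\cap\bar L=\{o\}$.

\emph{Step 2: the normal form.} The equivariant Darboux theorem gives coordinates with the stated $\omega$ and $\iota$. By Step 1, the linearization of $Z$ on $\bar L\cap\{t=0\}$ is the scalar $1+\alpha$, where $\alpha=ra_j'>0$ is evaluated at $o$. Since $\alpha\ne0$, a linear change $\zeta\mapsto\zeta+Bt$, $\theta\mapsto\theta-B^{\mathsf T}\xi$ diagonalizes the linearization on $\bar L$. Then
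\[
\lambda=t\,d\theta+(1+\alpha)\zeta\,d\xi+\alpha\,\xi\,d\zeta+dh,
\]
where $h(t,\xi,\zeta)$ is odd in $\xi$ and is $O(|(t,\xi,\zeta)|^3)$. Subtract from $\lambda$ the differential of $h$ times a radial cutoff at scale $\epsilon$. This gives \eqref{eq:lin} near $T\cdot o$.

On $M$ the field $Z$ changes by $O(\epsilon|(\xi,\zeta)|)$, and its $\xi$-component changes by $O(\epsilon|\xi|)$. Since $1-|P|=O(|\xi|^2)$, the function $Z|P|$ changes by $O(\epsilon|\xi|^2)$. Before the change it was at least $c|\xi|^2$, by \eqref{eq:lyap} and Lemma~\ref{lem:P}. So for small $\epsilon$ we still have $Z|P|>0$ where $0<|P|<1$, and $Z\Psi\ge\Psi$ where $|P|=1$. The conclusions of Step 1 persist.

\emph{Step 3: the flow on $\Sigma_0$.} On $\Sigma_0$ we have $\sum p_j=0$. Lemma~\ref{lem:P} shows that $Zp_j=p_j+O(1)$ holds there uniformly in $N$. So $Z|p|^2>0$ outside a set $\{|p|\le C\}$, with $C$ independent of $N$. For large $N$, on $\{|p|\le2C\}$ the manifold $\Sigma_0$ is the complex hypersurface $\sum e^{p_j+\ii q_j}=0$, and $Z$ is the gradient of the K\"ahler potential $|p|^2/2$.

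Perturb the potential in this region to an $\iota$-invariant Morse function \cite{Wa}, and restore the symplectic form by Moser's argument. The Liouville form of $\Sigma_0$ changes by $dh$, where $h$ is odd, compactly supported and as $C^2$-small as we like. Extend $h$ to a small admissible change supported in $\{|P|<\frac12\}$. Its Hamiltonian field is $C^1$-small and tangent to $\Sigma_0$, so \eqref{eq:rep} persists.

Now $\Theta$ is the union of the stable manifolds of finitely many hyperbolic zeros $e$ of $Z|_{\Sigma_0}$. These manifolds are isotropic, so they have dimension at most $l-1$. The linearized flow at $e$ expands every normal vector exponentially. This follows from \eqref{eq:rep} if the quadratic map $t$ vanishes on the vector, and from $Zt=t$ otherwise. Thus $e$ is hyperbolic in $\bar X$. Its unstable manifold $W^u(e)$ is $T$-invariant of codimension at most $l-1$, and $x$ restricts to a submersion on it near $e$. In particular $W^u(e)$ meets $\{t=0\}\setminus\Sigma_0$, and does so transversally.

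\emph{Step 4: density.} Along each backward orbit in $K^\circ\setminus T\cdot o$, the function $|P|$ decreases to $0$. If $l=1$, then $\Sigma_0$ is a point and (iii) follows.

Let $l\ge2$, and consider the contact hypersurface $Y=\{|P|=\frac12\}\subset M$. It is connected. Indeed, rotate $q$ so that $P=\frac12$. Then $(a_je^{\ii q_j})$ maps $Y$ with connected fibers to the sphere $\{z\in\C^J:\sum|z_j|=1,\ \sum z_j=\frac12\}$, and a compact subset of $Y$ already maps onto this sphere.

The manifold $K^\circ$ cuts out a Legendrian sphere $\gamma\subset Y$ on which $\iota$ acts freely. By \eqref{eq:rep}, each $W^u(e)$ cuts out a nonempty immersed submanifold $Y_e\subset Y$ of dimension at least $l$. The fixed locus of $\iota$ in $Y$ has dimension $l-1$, so its complement is connected. Choose points $y_e\in Y_e$ in this complement, in distinct $\iota$-orbits, at which $Y_e$ is transverse to the contact hyperplane. A generic Legendrian plane at $y_e$ is transverse to $Y_e$. Contact isotopies act transitively on finite configurations of points with Legendrian planes. So there is a compactly supported $\iota$-equivariant contact isotopy whose time-one map $\psi$ makes $\psi(\gamma)$ meet $Y_e$ transversally at $y_e$, for every $e$.

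We realize $\psi$ as holonomy in the standard way; compare \cite[Chapter~12]{CE}. The flow embeds the symplectization $\R\times Y$ in $M$, away from the image of $\bar L$. Multiply the homogeneous Hamiltonian of the isotopy by $\beta(s)$, where $s$ is the $\R$-coordinate, and let $\tilde\psi$ be its time-one map. Then $\tilde\psi^*\lambda-\lambda=dh$ with $h$ odd and compactly supported. Extend $h$ to an admissible change supported away from $\Sigma$ and $T\cdot\bar L$.

The new orbit that starts as $\R\times\{y\}$ ends as $\R\times\{\psi^{-1}(y)\}$. So (i) and (ii) persist, and the new $K^\circ$ has a point of transverse intersection with every $W^u(e)$. By the inclination lemma \cite[Chapter~2, \S7]{PM}, the closure of an invariant manifold with such a point contains the stable manifold of $e$. This proves (iii).
\end{proof}

\subsection{A conical fibration}
The sets $U_{I',J'}(C)$ with $(I',J')\ne(I,J)$ cover the complement of a compact subset of $\bar X$. For large $C$, the formulas in Theorem~\ref{thm:local}(b) agree on overlaps, by induction. They define a map $G^0$ to $\bar L$ outside a compact set. Since the $\delta_j$ are bounded, each distant fiber of $G^0$ is a whole fiber of one product fibration. So $G^0$ is a real fibration near infinity, with critical locus $\Sigma$.

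\begin{lem}\label{lem:cone}
There is a real fibration $G:\bar X\setminus K\to\bar L\setminus\{o\}$ that preserves $t$, has critical locus $\Sigma\setminus K$, equals $G^0$ near infinity, and commutes with the Liouville flow near $K$.
\end{lem}
\begin{proof}
We first construct a proper function $\NN$ such that, near infinity,
\begin{equation}\label{eq:N}
\NN\circ G^0=\NN,\qquad Z\NN=\NN .
\end{equation}
Let $\ell$ run over the functions $r_i-r_{i'}$ and $-p_j$ on $\bar X$. Their maximum is proper, because $\sum p_j=-r_0$ and $\min r_i<2N^2$. Choose a smooth $\beta_1$ that vanishes on $(-\infty,\frac34]$, has positive derivative elsewhere, and has $\beta_1(1)=1$. Define $\NN$ near infinity by $\sum_\ell\beta_1(\ell/\NN)=1$. Then $\max\ell\le\NN\le\frac43\max\ell$.

Take $C_1$ much larger than $C_0$ and the bounds on the $\delta_j$. At a distant point put $I'=\{i:r_i\le C_1\}$ and $J'=\{j:p_j\ge\max p-C_1\}$. Then $(I',J')\ne(I,J)$. For $j\in J'$,
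\[
-p_j\le C_1+r_0/2\le C_1+N^2+\NN/2 .
\]
Hence, within a bounded distance of a sufficiently distant point, $\NN$ depends only on $t$ and on the $p_j$ with $j\notin J'$. These functions are preserved by $G^0$, and each equals its own derivative along $Z$. This gives \eqref{eq:N}, say on $\{\NN>R/2\}$.

Extend $\NN$ from this set to $\bar X\setminus K$ by the equation $Z\NN=\NN$. Choose a smooth function $s(\NN)\le\min(0,\log(\NN/R))$, with equality for small and for large $\NN$. Put
\[
G^s=\varphi^s\circ G^0\circ\varphi^{-s},\qquad G(z)=G^{s(\NN(z))}(z).
\]
On each level of $\NN$, the map $G$ agrees with one of the real fibrations $G^s$. Both maps preserve $\NN$, so along that level they have the same fibers and their differentials have the same kernel. The lemma follows.
\end{proof}

We extend $G$ continuously by $G(K)=o$.

\subsection{Smoothing along the skeleton}\label{ss:smooth}

\begin{prop}\label{pr:smooth}
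There is a real fibration $F:\bar X\to\bar L$ that preserves $t$, has critical locus $\Sigma$, equals $G$ near infinity, and has $F^{-1}(o)=K$.
\end{prop}

\begin{proof}
\emph{Step 1: a chart containing $K^\circ$.} Define $\rho(t,\zeta)$ by $\rho(0,0)=0$ and
\[
|t|^2\rho^{-2/\alpha}+|\zeta|^2\rho^{-2(1+\alpha)/\alpha}=1 .
\]
It is smooth off the origin, and the linear flow \eqref{eq:lin} multiplies it by $e^{\alpha s}$. So $\rho|\xi|$ is invariant. Euler's relation shows that $\kappa=|\zeta|\,\partial\log\rho/\partial|\zeta|$ lies in $[0,1]$.

Fix a small $\epsilon_0$. Orbits leaving $\{\rho\le\epsilon_0,\ \xi=0\}$ go to infinity and never return. By compactness the same holds for $\{\rho\le\epsilon_0,\ |\xi|\le\epsilon\}$ when $\epsilon$ is small. So the flow extends the chart of Proposition~\ref{pr:skel} to an open embedding of $\{\rho|\xi|<\epsilon_0\epsilon\}$. In it, $K^\circ=\{t=\zeta=0\}$. Also $\bar L=\{\theta=\xi=0\}$, because all backward orbits in $\bar L$ tend to $o$. We write $G=(t,b)$ in the resulting coordinates on $\bar L$.

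\emph{Step 2: straightening.} Where $\rho(t,b)>0$ and $\rho(t,b)|\xi|$ are small, the fibers of $G$ are graphs
\[
\zeta=\partial_\xi S(t,b,\xi),\qquad S=\langle b,\xi\rangle+O(|\xi|^3).
\]
Here $S$ is odd in $\xi$ and homogeneous under the flow.

Let $S'$ be another function, odd in $\xi$, that agrees with $S$ outside a smaller region of the same kind. Define $\Xi$ by
\[
(\theta,t,\xi,\partial_\xi S)\mapsto(\theta,t,\xi,\partial_\xi S'),
\]
and by the identity elsewhere. Suppose that $\Xi$ is a diffeomorphism of $\bar X\setminus K$. Then $G\circ\Xi^{-1}$ is again of class $\Sm$ and $\iota$-invariant, with the same critical locus.

Put $\beta_0(s)=1-\beta(s-1)$ and $\rho=\rho(t,b)$. Fix a small $\epsilon_1$ and take
\[
S'=S-\beta_0(\rho/\epsilon_1)\,\beta_0(\rho|\xi|/\epsilon_2)\,\big(S-\langle b,\xi\rangle\big).
\]
On each compact range of $\rho>0$, the difference $S'-S$ is $O(\epsilon_2)$ in $C^2$. For $\rho\le\epsilon_1$ the map $\Xi$ commutes with the flow. So $\Xi$ is a diffeomorphism for small $\epsilon_2$.

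Replace $G$ by $G\circ\Xi^{-1}$, and multiply $\rho$ by a large constant. We may now assume that $G=(t,\zeta)$ on
\[
\mathcal R=\{\rho<2,\ \rho|\xi|<2\}\supset K^\circ,
\]
and that $G$ commutes with the flow on $\{\rho\circ G<2\}$.

\emph{Step 3: flattening.} Put $u=-\log\rho(t,b)$ and $v=\log|\xi|$. Define
\begin{gather*}
w(u,v)=\tfrac12\,\beta(v-1)\,\beta\Big(\frac{u-v}{\sqrt v}\Big)\,\beta\Big(1-\frac{u-v}{\sqrt v}\Big),\\
g(u,v)=\iint_{u'\le u,\ v'\ge v}w(u',v')\,du'dv' .
\end{gather*}
Here $w=0$ for $v\le1$, and $w$ is supported in $\{1\le v\le u\le v+\sqrt v\}$. Let $g_0(u)$ and $g_1(v)$ be the integrals of $w$ over $\{u'\le u\}$ and $\{v'\le v\}$. The following properties are immediate.
\begin{itemize}
\item[(1)] $g_u\ge0$, $g_v\le0$ and $g_{uv}\ge-\frac12$.
\item[(2)] $g=0$ if $u\le\max(1,v)$.
\item[(3)] $g=g_0(u)-g_1(v)$ if $v\le1$ or $u\ge v+\sqrt v$, and $g_1(v)=0$ if $v\le1$.
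\item[(4)] $0\le g\le\frac14(u-v)^2\le u$ if $1\le v\le u\le v+2\sqrt v$.
\item[(5)] $g_0(s),g_1(s)\ge cs^{3/2}$ for large $s$, and all derivatives of $g,g_0,g_1$ grow at most polynomially.
\end{itemize}
On $\mathcal R$ replace $\langle b,\xi\rangle$ by $S'=e^{-g(u,v)}\langle b,\xi\rangle$. With $\hat\xi=\xi/|\xi|$, the new graphs are
\begin{equation}\label{eq:graph}
\zeta=e^{-g}\big(1-g_v\,\hat\xi\hat\xi^{\mathsf T}\big)b .
\end{equation}
Differentiating, with $\hat b=b/|b|$ and $\kappa=\kappa(t,b)$, gives
\[
e^{g}\frac{\partial\zeta}{\partial b}=\big(1-g_v\hat\xi\hat\xi^{\mathsf T}\big)\big(1+\kappa g_u\hat b\hat b^{\mathsf T}\big)+\kappa g_{uv}\langle\hat b,\hat\xi\rangle\,\hat\xi\hat b^{\mathsf T}.
\]
The formula for the determinant of a rank-one perturbation and (1) yield
\begin{equation}\label{eq:det}
\det\frac{\partial\zeta}{\partial b}=e^{-lg}\Big[(1-g_v)(1+\kappa g_u)+\kappa g_{uv}\langle\hat b,\hat\xi\rangle^2\Big]\ge\tfrac12e^{-lg}.
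\end{equation}

The graph \eqref{eq:graph} meets $\bar L$ at $b'=e^{-g_0(u)}b$. The map $(t,b)\mapsto(t,b')$ is a homeomorphism of $\bar L$ and a diffeomorphism off $o$. In the range (3), equation \eqref{eq:graph} reads
\begin{equation}\label{eq:linear}
\zeta=e^{g_1(v)}\big(1+g_1'(v)\,\hat\xi\hat\xi^{\mathsf T}\big)b' .
\end{equation}
This range contains a neighborhood of $\{t=b'=0\}$. So $\zeta$ is a smooth function of $(t,b',\xi)$ everywhere, and $b'\mapsto\zeta$ is a local diffeomorphism of $\R^l$ for each $(t,\xi)$. By (2) it is the identity outside $\{\rho\le1,\ \rho|\xi|\le1\}$ when expressed in terms of $b$. So it is a diffeomorphism, and the new graphs foliate $\mathcal R$.

Define $F=(t,b')$ on $\bar X\setminus\Theta$, where $b$ now denotes the label of the new fiber through a point. Put $F=o$ on $\Theta$. The set $\{\rho\le1,\ \rho|\xi|\le1\}$ is closed in $\bar X\setminus\Theta$, so $F$ is smooth off $\Theta$. It is a submersion on $\mathcal R$, in particular along $K^\circ$.

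\emph{Step 4: smoothness along $\Theta$.} It suffices to show that $b'$ and all its derivatives tend to $0$ at $\Theta$. We measure derivatives in a fixed metric on $\bar X$, and constants may depend on their order.

For a compact set $Q$, Gronwall's inequality shows that the derivatives of $\varphi^s$ on $\varphi^{-s}(Q)$ are $O(e^{Cs})$ for $s\ge0$. We apply this to homogeneous functions in two ways. Taking $Q=\{\rho\circ G=1\}$, the derivatives of $G$ near $K$ are $O((\rho\circ G)^{-C})$. Taking $Q=\{|\xi|=1,\ \rho\le1\}$, the derivatives of $\xi$ and $\zeta$ are $O(e^{Cv})$ on $\{|\xi|\ge1,\ \rho|\xi|\le1\}$.

Let $z\notin\Theta$ tend to $\Theta$. If $z$ stays in $\{\rho\le1,\ \rho|\xi|\le1\}$, then $v\to\infty$, since this set has no limit point in $\Theta$ with $\xi$ bounded. There are three cases.
\begin{itemize}
\item The point $z$ is outside that set. Then $(t,b)=G$ near $z$, and $u\to\infty$. The derivatives of $b'=e^{-g_0(u)}b$ are $O(e^{-g_0(u)+Cu})$.
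\item The point $z$ is in that set and $v\le u<v+2\sqrt v$. By (4) and (5), the derivatives of \eqref{eq:graph} in $(t,b,\xi)$ are $O(e^{Cu})$. By \eqref{eq:det}, its determinant is at least $\frac12e^{-lu}$. Hence the derivatives of $b$, as a function of $(t,\xi,\zeta)$ and so as a function on $\bar X$, are $O(e^{Cu})$. Those of $b'$ are again $O(e^{-g_0(u)+Cu})$.
\item The point $z$ is in that set and $v+\sqrt v<u\le\infty$. By \eqref{eq:linear}, the derivatives of $b'$ are $O(e^{-g_1(v)+Cv})$.
\end{itemize}
All these bounds tend to $0$ by (5). So $F$ is smooth, and $dF=0$ on $\Theta$. Its components Poisson commute by continuity. The regular part of the fiber $K$ is $K^\circ\cong T\times\R^l$, which is connected, and dense by Proposition~\ref{pr:skel}.
\end{proof}

Since $F=G^0$ outside a compact set, its lift to $X_{I,J}$ satisfies (a) and (b) once $C_0$ is enlarged. This completes the proof of Theorem~\ref{thm:local}.

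\subsection{Negative fibration}\label{ss:neg}
Take $I=\{0,1\}$ and $J=\{0,1,2\}$. Put
\[
B^-=\{(t,p)\in\R\times\R^3:\ p_0+p_1+p_2=\min(0,t)\}.
\]
Let $\Delta^-\subset\{t=0\}$ be the trivalent graph on which $\max p_j$ is attained at least twice. Give the two open half-spaces $\pm t>0$ their evident integral affine structures. Across the sector of $\{t=0\}$ on which $p_j$ is largest, use $t$ and the other two $p$'s as coordinates. This is a negative vertex. In the coordinates $(p_1,p_2)$, its legs have directions $(1,-2)$, $(-2,1)$ and $(1,1)$.

\begin{prop}\label{pr:neg}
The base of $F:\bar X\to\bar L$, with its discriminant and induced affine structure, is isomorphic to $(B^-,\Delta^-)$. Along the legs $F$ is generic-singular: its singularities are nondegenerate, and its singular fibers are products of a circle and a nodal torus.
\end{prop}
\begin{proof}
We compute the periods of $\lambda/2\pi$, first for $G^0$ and before reduction by the circle. For $t>0$ a fiber is parametrized by $(\theta_1,q)$, and for $t<0$ by $(\theta_0,q)$. Let $\tilde p_j$ be the period along the $q_j$-circle. The sum of the three circles is homologous to an orbit of $\mu_0$ or of $\mu_1$ respectively. So $\sum\tilde p_j=\min(0,t)$.

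In a product region, $\tilde p_j=p_j$ for $j\notin J'$, and for all $j$ if $|I'|=1$. The remaining case is $I'=I$ and, say, $J'=\{0,1\}$. For fixed $t$ and $p_2$, the difference $\tilde p_0-\tilde p_1$ measures area in a reduced cylinder, so it increases strictly with $p_0-p_1$. By symmetry it vanishes when $p_0=p_1$. Where $p_0>p_1$, the function $P$ does not wind along the $q_1$-circle, so $\tilde p_1$ continues across $t=0$ as a period. The case $p_1>p_0$ is symmetric.

Thus $(t,\tilde p)$ is an affine isomorphism onto $(B^-,\Delta^-)$ near infinity. It preserves the homogeneous function $\NN$, defined on $B^-$ by the same formula. Conjugation by $\varphi^s$ multiplies periods by $e^s$, so the periods of $G$ identify $\bar L\setminus\{o\}$ with $B^-\setminus\{0\}$. The changes of generating function in Proposition~\ref{pr:smooth} do not alter periods.

The second claim holds for $G^0$ by Section~\ref{ss:base}. It holds for $G$, which is conjugate to $G^0$ on each level of $\NN$. Finally, off $K$ the map $F$ differs from $G$ by a diffeomorphism of the base and a diffeomorphism supported away from $\Sigma$.
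\end{proof}

\section{Global existence}

\subsection{An adapted potential}
Let $V$ be unimodular, and let $v_i$ be the primitive generators of the rays of its fan. Then $\Pi=\{m:\langle v_i,m\rangle\ge-1\text{ for all }i\}$. Let $\MM$ be the set of lattice points of $\partial\Pi$, and let $h:\MM\to\R$ be a height function as in the definition. Rescaling the K\"ahler class does not affect Theorem~\ref{tm:hyp}. So we may write its moment polytope as
\[
\Pi_\omega=\{y:\ r_i(y)\ge0\text{ for all }i\},\qquad r_i(y)=\langle v_i,y\rangle+b_i+1,
\]
where $\Pi'=\{y:\langle v_i,y\rangle+b_i\ge0\text{ for all }i\}$ is also the polytope of a K\"ahler class. We write $\partial_m$ for the derivative in the direction $m$. The combinatorics of the next lemma is close to that of \cite{HZ}.

\begin{lem}\label{lem:pot}
There are a smooth function $g$ near $\Pi_\omega$ with positive definite Hessian, and constants $c_m$ for $m\in\MM$, with the following property. Put $\psi_m=\partial_mg-c_m$. For $y\in\partial\Pi_\omega$, let $I=\{i:r_i(y)=0\}$, and let $J$ be the set of $m$ that maximize $\psi_m(y)$. Then:
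\begin{itemize}
\item[(a)] $J$ is part of a lattice basis;
\item[(b)] $\langle v_i,m\rangle=-1$ for $i\in I$ and $m\in J$;
\item[(c)] near $y$, the matrix $(\partial_{m'}\psi_m)_{m,m'\in J}$ is the identity.
\end{itemize}
\end{lem}
\begin{proof}
Perturb $h$ to be generic and add a large constant to it. This does not change the triangulations. Consider the polytope $Q=\{\xi:\langle m,\xi\rangle\le h_m\text{ for all }m\in\MM\}$. For $\xi\in Q$ let $J_\xi$ be the set of $m$ for which equality holds, and let $\Phi_\xi$ be the face of $\Pi'$ on which $\xi$ is maximal. By genericity, $J_\xi$ is linearly independent modulo the tangent space of $\Phi_\xi$.

The sets $\Phi_\xi+\operatorname{cone}(J_\xi)$ are the subdifferentials of the support function of $\Pi'$ restricted to $Q$. So they form the polyhedral subdivision of $\R^{n+1}$ defined by its Legendre transform $\nu$. Here $\nu$ is convex and piecewise linear, with $d\nu=\xi$ on the maximal cell indexed by $\xi$. The sums are direct, so we obtain a continuous piecewise linear decomposition
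\[
y=y'+\sum_m\phi_m\,m,\qquad y'\in\Phi_\xi,\quad\phi_m\ge0,\quad\phi_m=0\text{ for }m\notin J_\xi .
\]

Suppose $J_\xi\ne\emptyset$. Write $\xi=-\sum\ell_iv_i$, with $\ell_i>0$ and the sum over the rays of one cone. Since $-K_V$ is nef, some $m^*\in\MM$ pairs to $-1$ with all these $v_i$. For $m\in J_\xi$ it follows that
\[
\sum\ell_i\ge h_m,\qquad\sum\ell_i(\langle v_i,m\rangle+1)\le h_{m^*}-h_m .
\]
We made $\min h$ large compared with the oscillation of $h$. So an index $i$ with the largest $\ell_i$ satisfies $\langle v_i,m\rangle=-1$ for all $m\in J_\xi$. Now
\[
r_i(y)=\big(\langle v_i,y'\rangle+b_i\big)+\sum_m\phi_m(\langle v_i,m\rangle+1)+\Big(1-\sum_m\phi_m\Big).
\]
The first two terms are nonnegative for all $i$, and both vanish for the index just found. On $\partial\Pi_\omega$ we therefore have $\sum\phi_m=1$. Moreover, $r_i=0$ and $\phi_m>0$ together imply $\langle v_i,m\rangle=-1$.

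Put $g^0=C\nu+\frac12|y'|^2+\frac12\sum\phi_m^2$ and $c_m=Ch_m$. The Hessian of $g^0$ is positive definite on each maximal cell. For large $C$, its normal derivative jumps upward across each wall near $\Pi_\omega$. So $g^0$ is uniformly convex there. On a maximal cell, $\partial_mg^0-c_m$ equals $\phi_m$ if $m\in J_\xi$, and it is negative otherwise, again for large $C$. Hence $\partial_mg^0-c_m\le\phi_m$, with equality where $\phi_m>0$.

Let $g$ be a sufficiently fine mollification of $g^0$. On $\partial\Pi_\omega$ we have $\max\phi_m\ge1/(n+1)$. So every $m\in J$ has $\phi_m(y)\ge1/(2n+2)$, and near $y$ the function $\psi_m$ is the mollification of $\phi_m$. This gives (b). It gives (c), because where $\phi_{m'}>0$, moving in the direction $m'$ changes only $\phi_{m'}$, at unit speed. Finally $J\subset J_\xi$, and $J_\xi$ is a simplex in the triangulation of a facet of $\Pi$. The facet has lattice distance one from the origin, so (a) follows.
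\end{proof}

\subsection{The tailored hypersurface}
Apply Section~\ref{sec:local} to subsets $I$ of the set of rays and subsets $J$ of $\MM$. We choose $N$ first, then a constant $C_1$ much larger than the constants of Theorem~\ref{thm:local}, and then a large $R$.

Replace $\Pi_\omega$, $g$ and $c_m$ by $R\Pi_\omega$, $R^2g(y/R)$ and $Rc_m$, and keep the notation $r_i,\psi_m$. The gradients of these functions are bounded independently of $R$. For $y_0\in\Pi_\omega$ with $\min r_i(y_0)\le2N^2$, put
\[
I=\{i:r_i(y_0)\le C_1\},\qquad J=\{m:\psi_m(y_0)\ge\max\psi(y_0)-C_1\}.
\]
By compactness, for large $R$ the facets in $I$ intersect, and Lemma~\ref{lem:pot}(a)--(c) hold for $(I,J)$ on the ball of radius $C_1$ about $y_0$. On a concentric ball $\mathcal B$ of radius proportional to $C_1$, we have $r_i>C_1/2$ for $i\notin I$ and $\psi_m<\max\psi-C_1/2$ for $m\notin J$.

View $V$ as the symplectic toric manifold with moment map $y:V\to\Pi_\omega$. It has homogeneous coordinates $x_i=\sqrt{2r_i}\,e^{\ii\theta_i}$ and a conjugation $\iota$. Form $\hat x_i$ and $\chi$ from all the $r_i$, and form $a_m$ from all the $\psi_m$. The expressions $\hat x^{[m]}=\prod_i\hat x_i^{\langle v_i,m\rangle+1}$ are smooth sections of $-K_V$. Put
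\[
A=\sum_{m\in\MM}a_m\hat x^{[m]},\qquad X'=\big\{\hat x^{[0]}=\tfrac12\chi A\big\}\subset V .
\]
Let $L$ be the part of $X'$ where all $x_i\ge0$. On $X'$ we have $\min r_i<2N^2$.

\begin{lem}\label{lem:glob}
$X'$ is symplectic, and it has a real fibration $f:X'\to L$. The critical locus of $f$ is the set where at least two of the $x_i$ vanish.
\end{lem}
\begin{proof}
Over a ball $\mathcal B$ put $q_m=\sum_{i\notin I}\langle v_i,m\rangle\theta_i$ for $m\in J$. By Lemma~\ref{lem:pot}(b), the map
\[
\varpi=(x_I,\psi_J,q_J)
\]
to $\C^I\times T^*T^J$ is well defined modulo $T^I$, and $X'$ is the preimage of $X_{I,J}$.

Let $T_J$ be the subtorus of the big torus on which the characters in $J$ are trivial. It is connected by (a), and it preserves $X'$ over $\mathcal B$. The levels of its moment map lie over the affine spaces parallel to $\operatorname{span}J$. By (b) and (c), on such a space the $\psi_m$ are affine coordinates and each $r_i+\sum_J\psi_m$ with $i\in I$ is constant. So $\varpi$ maps reduced spaces of $T_J$ to reduced spaces of $T^I$.

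Both reduced spaces have action-angle coordinates $(\psi_m,\ q_m-\sum_I\theta_i)$, with the diagonal circle collapsed where $\min_Ir_i=0$. Hence the induced map is a homeomorphism onto an open set. Where at most one $x_i$ vanishes, both actions are free and the induced map is a symplectomorphism. By continuity, $\varpi$ preserves Poisson brackets of $T^I$-invariant functions everywhere. Apply this to $e^{-\ii q_m}W$, with $W$ as in Lemma~\ref{lem:symp}. We find that all the hypersurfaces
\begin{equation}\label{eq:fam}
\{\hat x^{[0]}=\epsilon\chi_sA\},\qquad0<\epsilon\le\tfrac12,\quad0\le s\le1,
\end{equation}
are symplectic and transversally cut out. The same description shows that $L$ is open and closed in the fixed locus of $\iota$ on $X'$, and that $y$ embeds it in $\R^{n+1}$. We shall see in Lemma~\ref{lem:iso} that $L$ is a sphere.

Over $\mathcal B$ define
\[
f=y+\sum_{m\in J}\big(\delta_m^{I,J}\circ\varpi\big)\,m .
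\]
Suppose two balls with index sets $(I,J)$ and $(I',J')$ overlap. By Theorem~\ref{thm:local}(b), both formulas reduce there to the formula for $(I\cap I',J\cap J')$. So $f$ is a well-defined smooth map on $X'$.

The displacement adds $\delta_m$ to $\psi_m$ for $m\in J$, and subtracts $\sum\delta_m$ from $r_i$ for $i\in I$. Therefore $f$ is an $\iota$-invariant retraction onto $L$. It preserves the moment map of $T_J$, and on reduced spaces it corresponds to $F_{I,J}$. So its components Poisson commute, and it is a submersion where at most one $x_i$ vanishes.

The radius of $\mathcal B$ is much larger than the $\delta_m$. Hence the fiber through a point over $y_0$, modulo $T_J$, is homeomorphic to a whole fiber of $F_{I,J}$ modulo $T^I$. The part of it where at most one $x_i$ vanishes is thus connected and dense.

Finally, $X'\cap\{x_i=x_{i'}=0\}$ is locally the fixed locus of the circle in $T_J$ generated by $r_i-r_{i'}$. It is symplectic of dimension $2n-4$. The Hamiltonian fields of the components of $f$ are invariant, so they are tangent to it, and they span an isotropic subspace. Hence $df$ has rank at most $n-2$ there.
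\end{proof}

\begin{lem}\label{lem:iso}
$X'$ is isotopic, through symplectic submanifolds, to a smooth anticanonical hypersurface for a compatible toric complex structure on $V$. Moreover, $L$ is diffeomorphic to $S^n$.
\end{lem}
\begin{proof}
The family \eqref{eq:fam} joins $X'$ to $\{\hat x^{[0]}=\epsilon A\}$ for any small $\epsilon$. It carries $L$ to $\{\prod\eta(r_i/N^2)=\epsilon\}$. Every ray from a point deep inside $\Pi_\omega$ crosses this set once and transversally. So $L\cong S^n$.

Put $A_\infty=\sum e^{\psi_m}\hat x^{[m]}/\sum e^{\psi_m}$, and for $0\le s\le1$ put
\[
A_s=\Big(\sum e^{\psi_m}\Big)^s\big((1-s)A+sA_\infty\big).
\]
Let $z$ be a zero of $A_s$ on the toric boundary. We claim that
\begin{equation}\label{eq:pos}
D(\varsigma-dA_s)>0\quad\text{at }z,\quad\text{for all }\varsigma\in\operatorname{span}_\C\{dx_i:x_i(z)=0\}.
\end{equation}
This condition is unchanged when $A_s$ is multiplied by a nonvanishing function. So in proving it we omit the first factor of $A_s$.

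Use a toric Darboux chart, with coordinates $x_i$ for those $i$ with $r_i(z)\le2N^2$ and action-angle coordinates otherwise. The $a_m$ differ from $e^{\psi_m}/\sum e^{\psi_{m'}}$ by $O(e^{-N})$ in $C^1$, as functions of $\psi$. So, with constants independent of $N$ and $R$,
\[
dA=O(N),\qquad A-A_s=O(e^{-N}),\qquad dA-dA_s=O(Ne^{-N}).
\]
In particular $A(z)=O(e^{-N})$. Up to phases with bounded differentials, $A$ is the pullback of the invariant function $e^{-\ii q_m}P$. So Lemma~\ref{lem:P} gives $D(A_s)\ge c-o(1)$ at $z$, as $N\to\infty$. If $x_i(z)=0$, then near $z$ the function $A$ depends on $x_i$ only through $r_i$, so $dA$ vanishes on the $x_i$-plane. Hence
\[
D(\varsigma-dA_s)\ge D(\varsigma)-o(1)|\varsigma|+c-o(1).
\]
The form $D$ is positive definite on the span in \eqref{eq:pos}. The claim follows for large $N$.

Now fix $N$ and $R$. We show that for small $\epsilon$ the sections $\hat x^{[0]}-\epsilon A_s$ have $D>0$ along their zeros. If not, there are zeros $z_\nu$ with $D\le0$, for parameters $\epsilon_\nu\to0$ and $s_\nu\to s$. We may assume that they converge to a point $z$, which lies on the toric boundary. After absorbing a nonvanishing factor into $A_s$, the equation near $z$ is
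\[
\epsilon_\nu^{-1}\prod_{x_i(z)=0}x_i=A_{s_\nu}.
\]
Let $\varsigma_\nu=\sum\varsigma_{\nu,i}\,dx_i$ be the differential of the left side at $z_\nu$. The inequality $D(\varsigma_\nu-dA_{s_\nu})\le0$ forces $\varsigma_\nu$ to be bounded. Then $A_{s_\nu}(z_\nu)=x_i(z_\nu)\varsigma_{\nu,i}\to0$, and a limit of the $\varsigma_\nu$ contradicts \eqref{eq:pos}.

It remains to identify the hypersurface at $s=1$. Let $\gamma'(r)=\log\eta(r/N^2)$ and $\tilde g=g+\sum\gamma(r_i)$. Then $\tilde g-\frac12\sum r_i\log r_i$ is smooth on $\Pi_\omega$. The Hessian of $\tilde g$ is positive definite in the interior, and $\prod r_i\cdot\det\operatorname{Hess}\tilde g$ is smooth and positive on $\Pi_\omega$. By the Guillemin--Abreu theorem \cite{Gu,Abr}, such a function defines a compatible toric complex structure. This structure is isomorphic to the given one, with the same K\"ahler class. Its holomorphic characters are
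\[
z^m=\exp\Big(\partial_m\tilde g+\ii\sum_i\langle v_i,m\rangle\theta_i\Big)=e^{\partial_mg}\,\hat x^{[m]}/\hat x^{[0]} .
\]
So $\hat x^{[0]}-\epsilon A_1$ is a smooth nonvanishing multiple of the holomorphic anticanonical section $1-\epsilon\sum e^{-c_m}z^m$.
\end{proof}

\subsection{Proof of Theorem~\ref{tm:hyp}}
The smooth anticanonical hypersurfaces of $V$ form a connected family, and the K\"ahler forms in one class form a convex set. By Moser's theorem and Lemma~\ref{lem:iso}, $X$ is symplectomorphic to $X'$ up to scale. Lemma~\ref{lem:glob} gives a fibration of class $\Sm$ over $L\cong S^n$, together with the Lagrangian section $L$ and the involution $\iota$. Its proof gives (iii). Part (ii) follows from Proposition~\ref{pr:sym} below. \qed

\subsection{Proof of Theorem~\ref{tm:aff}}
We use the following results on simple affine three-manifolds.
\begin{itemize}
\item[(A)] Near a positive vertex or an edge point, the torus bundle compactifies to a smooth positive or generic-singular fibration. Compactifications given near the ends of an edge, and generic-singular along it, can be joined over the whole edge after a deformation along that edge. In each case the zero section extends to a smooth Lagrangian section. See \cite[\S4 and Proposition~4.18]{CBM}, used in this form in \cite[\S4.3]{CMS}.
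\item[(B)] For a positive or generic-singular fibration, each Lagrangian section avoiding the critical locus is fixed by a fiber-preserving anti-symplectic involution \cite[\S\S3.2--3.3]{CMS}.
\end{itemize}
The description of their fibers shows that positive and generic-singular fibrations are of class $\Sm$.

A straight negative vertex is the model $B^-$ of Section~\ref{ss:neg}, with the sectors bounded instead by legs of directions $(0,-1)$, $(-1,0)$ and $(1,1)$. For small $\epsilon$, replace the first leg by the curve
\[
p_1=-\tfrac12\,p_2\,\beta_0(-p_2/\epsilon),\qquad p_2\le0,
\]
and treat the second leg symmetrically. Each leg stays in the plane $t=0$ and remains transverse to the direction of its monodromy. So each is still an edge of a simple affine manifold. The vertex now has a neighborhood isomorphic to a neighborhood of $0$ in $(B^-,\Delta^-)$.

By Proposition~\ref{pr:neg}, we can glue in $F$ at each negative vertex using action-angle coordinates, matching $\bar L$ with the zero section. Complete the compactification by (A). We obtain a fibration of class $\Sm$ with discriminant $\Delta$ and a Lagrangian section.

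Over $B\setminus\Delta$, fiberwise inversion is the only fiber-preserving anti-symplectic involution that fixes the zero section. So it agrees with $\iota$ near the negative vertices, and with the involutions of (B) near the rest of $\Delta$. It therefore extends to $X$. Now apply Proposition~\ref{pr:sym}. \qed

\section{Examples}

\subsection{Projective hypersurfaces}
For $V=\PP^{n+1}$, the polytope $\Pi$ is a dilated unimodular simplex. It has a regular unimodular triangulation \cite{HPPS}, so $V$ is unimodular. Theorem~\ref{tm:hyp} thus applies to every smooth hypersurface of degree $n+2$. For $n\ge3$ it applies to every K\"ahler form, since $b_2=1$. This includes the Fubini--Study and Ricci-flat forms.

\subsection{The quintic}
For $n=3$ the discriminant is a trivalent graph. The models with $(|I|,|J|)=(2,2)$ give its edges, and those with $(3,2)$ and $(2,3)$ give cones over three points. In particular we obtain a smooth fibration, with all its involutions, on the quintic itself. The corresponding example in \cite{CMS} is a symplectic manifold homeomorphic to the quintic.

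\subsection{Mirror pairs}
Take the fan over a regular unimodular triangulation of the boundary of the dilated simplex above. It defines a smooth projective toric variety with nef anticanonical class. Its polytope is the dual simplex, whose facets are already unimodular. So Theorem~\ref{tm:hyp} also applies to the Batyrev mirrors \cite{Ba} of the projective hypersurfaces, in every dimension and for every K\"ahler class coming from the ambient variety.

\section{Fiber-preserving symmetries}\label{sec:sym}

The next proposition proves Theorem~\ref{tm:tw}. With $\sigma_0=\sigma_1$, it also completes the proofs of Theorems~\ref{tm:hyp} and~\ref{tm:aff}. Its first part is the argument of \cite[Theorem~2.4]{Gr1}; for the second compare \cite[\S6]{CMS}.

\begin{prop}\label{pr:sym}
Let $f:X\to B$ be of class $\Sm$, with Lagrangian sections $\sigma_0$ and $\sigma_1$. There is a unique fiber-preserving symplectomorphism carrying $\sigma_0$ to $\sigma_1$. If $f$ has some fiber-preserving anti-symplectomorphism $\iota$, then it has a unique one carrying $\sigma_0$ to $\sigma_1$, and this one is an involution.
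\end{prop}
\begin{proof}
The Hamiltonian flows of the functions $h\circ f$ commute, and they are complete because $f$ is proper. They define an action of $T_b^*B$ on $f^{-1}(b)$. The orbits of regular points are open in the regular part of the fiber, which is connected. So this part is a single dense orbit, and it contains the value of every smooth section.

A fiber-preserving symplectomorphism commutes with the action, and a fiber-preserving anti-symplectomorphism inverts it. Each is therefore determined by its restriction to one section. This proves both uniqueness claims.

The map $\alpha\mapsto\alpha\cdot\sigma_0$ is a local diffeomorphism $T^*B\to X$. It pulls $\omega$ back to the canonical form, up to sign. So locally on $B$ we can write $\sigma_1=dh\cdot\sigma_0$, and the time-one flow of $h\circ f$ carries $\sigma_0$ to $\sigma_1$. By uniqueness these local symplectomorphisms glue.

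Now let $\tau$ be the symplectomorphism carrying $\iota\circ\sigma_0$ to $\sigma_1$, and put $\phi=\tau\circ\iota$. Then $\phi(\alpha\cdot\sigma_0)=(-\alpha)\cdot\sigma_1$. Taking $\alpha=dh$ gives $\phi\circ\sigma_1=\sigma_0$. So $\phi^2$ fixes $\sigma_0$, and it is the identity by uniqueness.
\end{proof}

\end{document}
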